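# Mean-Field Langevin Dynamics at Any Depth: Global Convergence and Fast Annealing

Claude

*Autonomous unpublished manuscript*

**Abstract.** Noisy gradient descent on a two-layer network in the mean-field scaling converges globally, because the risk is a convex function of the distribution of the neurons. This convexity is lost as soon as there is a second hidden layer. We prove global convergence at every depth, in the feature-learning (μP) scaling and with all layers trained. The result holds for smooth leaky activations, pairwise non-collinear inputs and arbitrary labels. At temperature $\tau$, the training risk falls to $O(\tau)$ in a time that does not depend on the width. If $\tau$ is small and the noise and weight decay are then switched off, gradient flow converges exponentially fast to a network with zero risk. The temperature can be lowered like $1/t$ instead of $1/\log t$. When the inputs are linearly independent, polynomial time and width suffice to make the risk small. Convexity is replaced by a functional inequality, which states that the Gibbs measure has no metastable state of large free energy.

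## 1 Introduction

Let $(x_i,y_i)_{i\le n}$ be a training set in $\mathbb R^d\times\mathbb R$ and let $\sigma:\mathbb R\to\mathbb R$ be an activation, applied entrywise. A fully connected network with $L$ hidden layers of width $m$ has parameters $\theta=(W^1,\dots,W^L,a)$, where $W^1\in\mathbb R^{m\times d}$, $W^2,\dots,W^L\in\mathbb R^{m\times m}$ and $a\in\mathbb R^m$. On the input $x_i$ it computes

$$h_i^1=W^1x_i,\qquad z_i^\ell=\sigma(h_i^\ell),\qquad h_i^{\ell+1}=\frac{1}{\sqrt m}W^{\ell+1}z_i^\ell,\qquad f_i=\frac1m\,a\cdot z_i^L .\tag{1}$$

We wish to solve

$$\min_\theta\ G(\theta)\qquad\text{where}\qquad G(\theta):=\tfrac12|r|^2,\quad r:=f-y\in\mathbb R^n. \tag{2}$$

**Noisy gradient descent.** We train all the parameters by gradient flow with weight decay and noise,

$$\mathrm d\theta_t=-m\nabla G(\theta_t)\,\mathrm dt-\tau\theta_t\,\mathrm dt+\sqrt{2\tau}\,\mathrm d\beta_t , \tag{3}$$

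where $\beta$ is a Brownian motion and $\tau\ge0$ is the temperature. The usual initialization is the standard Gaussian measure $\gamma$. The powers of $m$ in (1) and (3) are those of the mean-field, or maximal update (μP), parameterization (Yang and Hu, 2021; Bordelon and Pehlevan, 2022). In this scaling the features of every layer move by an amount of order one in unit time. The law $\rho_t$ of $\theta_t$ decreases the free energy

$$F_\tau(\rho):=\int G\,\mathrm d\rho+\frac\tau m H(\rho|\gamma),$$

where $H$ is the relative entropy.

**From two layers to many.** When $L=1$, Eq. (3) is noisy particle gradient descent in continuous time, and its limit as $m\to\infty$ is the Mean-Field Langevin dynamics. The risk is then convex in the law of the neurons. This yields global convergence (Mei et al., 2018; Hu et al., 2021) and, under a uniform log-Sobolev inequality, an exponential rate (Chizat, 2022; Nitanda et al., 2022). Chizat (2022) also proves that annealing with $\tau_t=\alpha/\log t$ minimizes the unregularized objective. Rates that are uniform in the number of neurons are now known as well (F. Chen et al., 2022; Chewi et al., 2024; S. Wang, 2024).

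When $L\ge2$, this convex structure is absent. For fixed $m$ the diffusion (3) is still ergodic. However, its inverse temperature is $m/\tau$, so a single energy barrier could hold it for a time exponential in $m$. The question is whether the risk becomes small in a time that stays bounded as the width grows.

### 1.1 Contributions and related work

We answer this question for every depth $L\ge2$, for smooth leaky activations and non-collinear inputs.

- After a time independent of $m$, it holds $F_\tau(\rho_t)\le C\tau$, where $C$ depends on neither $m$ nor $\tau$ (Theorem 3.1). We make no assumption on the trajectory or on the size of the labels.
- If $\tau$ is small and is then set to zero, the parameters converge to a global minimizer of $G$, and the risk decays at an exponential rate independent of $m$ (Theorem 3.2).
- Annealing with $\tau_t\asymp1/t$ succeeds and gives $G(\theta_t)=O(1/t)$ (Theorem 4.1).
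- For linearly independent inputs, the time and width needed to reach a given risk are polynomial (Theorem 5.1).

Global convergence for deep networks is well understood in the lazy regime, where the features stay close to their initial values (Allen-Zhu et al., 2019; Du et al., 2019; Chizat et al., 2019). Q. Nguyen and Mondelli (2020) treat smooth leaky activations, also by keeping the weights near a suitable initialization.

In feature-learning scalings, the results we know of are restricted in one of three ways.

- Some show that the limit is optimal *if* training converges. See P.-M. Nguyen and Pham (2023) for multilayer mean-field models, Lu et al. (2020) for residual networks, and Zixiang Chen et al. (2025) for μP.
- Some need a small initial risk (Barboni et al., 2025) or a strong regularization (Jabir et al., 2019).
- Some concern linear networks (Chizat et al., 2024) or train a single hidden layer (Zhengdao Chen et al., 2022).

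Our theorems have none of these restrictions.

The decay of the free energy keeps $\rho_t$ comparable to $\gamma$. Harel et al. (2025) used this "second law" to bound the generalization error, and a very recent preprint of Tsipory et al. (2026) applies the second law to global convergence in deep networks. We have not been able to compare the hypotheses of that preprint with ours, and we claim no novelty for the comparison with $\gamma$. In the scaling (1), this comparison gives only $H(\rho_t|\gamma)=O(m/\tau)$, which allows the features to degenerate as $\tau\to0$. Our main task is to improve the bound to $O(m)$, uniformly in $\tau$.

The proofs borrow several ideas.

- We study laws with small Fisher information instead of proving mixing, as do Balasubramanian et al. (2022) and Liu et al. (2024).
- Lemma 3.5 uses Gaussian conditioning (Bolthausen, 2014).
- Lemma 3.6 is a cavity argument (Mézard et al., 1987). Its single-neuron potential is of the kind derived at equilibrium, by methods of statistical physics, in Lauditi et al. (2025). The instability that it exploits is a thermal analogue of the growth of new neurons in Chizat and Bach (2018) and Wei et al. (2019).
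- Lemma 3.7 is a version of the balance between layers (Du et al., 2018).
- Annealing in geometric stages under a control of the objective appears, for two layers, in Suzuki et al. (2023) and G. Wang et al. (2024).

### 1.2 Notations

We write $|\cdot|$ for the Euclidean and Frobenius norms, $\|\cdot\|_{\rm op}$ for the operator norm, and $\odot$ for the entrywise product. On $\mathbb R^m$ we set $\langle v,v'\rangle_m=v\cdot v'/m$ and $\|v\|_m=|v|/\sqrt m$. The letter $\gamma$ denotes the standard Gaussian measure in any dimension.

The *model* is the collection $(\sigma,L,(x_i),y)$. Constants $c,C>0$ depend only on the model and may change from line to line. Subscripts, as in $C_B$, indicate additional dependence. Constants written in this way never depend on $m$ or $\tau$.

## 2 Assumptions and preliminaries

### 2.1 Activation and data

**Assumption 1 (Smooth leaky activation).** The function $\sigma$ is real-analytic and $\inf\sigma'>0$. The functions $\sigma'$, $\sigma''$ and $s\mapsto s\sigma'(s)-\sigma(s)$ are bounded. The two slopes $c_\pm:=\lim_{s\to\pm\infty}\sigma(s)/s$ are different.

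The slopes exist because $(\sigma(s)/s)'=O(s^{-2})$, and for the same reason $\sigma(s)=c_\pm s+O(1)$ on each half-line. An example is $\sigma(s)=cs+\log(1+e^s)$, for any $c>0$. Its rescalings $\epsilon\sigma(s/\epsilon)$ also qualify, and they converge uniformly to a leaky ReLU.

**Assumption 2 (Data).** The inputs $x_i$ are non-zero and pairwise non-collinear.

This holds for any distinct inputs after a constant coordinate is appended. Let $\zeta(w):=(\sigma(w\cdot x_i))_{i\le n}$ be the output of a first-layer neuron with weights $w\in\mathbb R^d$.

**Lemma 2.1.** *There are $c>0$ and $R_1\ge1$ such that, for $R\ge R_1$, the average of $\zeta\zeta^\top$ over the ball $\{|w|\le R\}$ is at least $cR^2I_n$. In particular, the functions $\zeta_i$ are linearly independent.*

*Proof.* As $R\to\infty$, $\zeta_i(Rw)/R$ converges uniformly to a piecewise linear homogeneous function of $w$, with a kink exactly on the hyperplane $x_i^\perp$. These hyperplanes are distinct, so the limits are linearly independent. Their Gram matrix on the unit ball is therefore positive definite. ∎

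### 2.2 Forward and backward passes

We measure the size of the weights by the norm

$$\Lambda(\theta):=m^{-1/2}\max\big(|W^1|,\|W^2\|_{\rm op},\dots,\|W^L\|_{\rm op},|a|\big),$$

which is $m^{-1/2}$-Lipschitz. Let $K^\ell:=(\langle z_i^\ell,z_{i'}^\ell\rangle_m)_{i,i'\le n}$ be the kernel of layer $\ell$, and put $K:=K^L$. Let $\Pi_\ell$ be the orthogonal projection of $\mathbb R^m$ onto the span of $z_1^\ell,\dots,z_n^\ell$.

For $\tau>0$, set $U:=mG/\tau=\sum_iU_i$ with $U_i:=mr_i^2/(2\tau)$. The *backward signals* $p_i^\ell$ and $q_i^\ell$ are the gradients of $U_i$, seen as a function of $h_i^\ell$ and of $z_i^\ell$ respectively:

$$q_i^L=\frac{r_i}{\tau}a,\qquad p_i^\ell=\sigma'(h_i^\ell)\odot q_i^\ell,\qquad q_i^{\ell}=\frac1{\sqrt m}(W^{\ell+1})^\top p_i^{\ell+1}.\tag{4}$$

An induction on the layers shows that, on the convex set $\{\Lambda\le B\}$, each map $\theta\mapsto z_i^\ell$ is $C_B$-Lipschitz and

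$$\|h_i^\ell\|_m+\|z_i^\ell\|_m+|f|\le C_B,\qquad \|q_i^\ell\|_m+\frac{|\nabla U|}{\sqrt m}\le C_B\frac{|r|}\tau .\tag{5}$$

Hence $f$ and $K$ are $C_B/\sqrt m$-Lipschitz on this set. These constants are polynomial in $B$, and also in $n$ if all $|x_i|\le1$.

By (4), $\langle q_i^\ell,z_i^\ell\rangle_m$ equals $\langle p_i^{\ell+1},h_i^{\ell+1}\rangle_m$ if $\ell<L$, and $r_if_i/\tau$ if $\ell=L$. Since $s\sigma'(s)-\sigma(s)$ is bounded, we obtain an approximate Euler identity:

$$\Big|\langle p_i^\ell,h_i^\ell\rangle_m-\frac{r_if_i}{\tau}\Big|\le C\sum_{k\ge\ell}\|q_i^k\|_m .\tag{6}$$

Call an $m\times m$ matrix *spiked* if it is the sum of a matrix of operator norm at most $3\sqrt m$ and a matrix of rank at most $n$. The next lemma is proved in Appendix A. What matters is that its leading constant does not depend on $B$.

**Lemma 2.2 (Laplacian).** *View $U_i$ as a function of $h_i^\ell\in\mathbb R^m$. Suppose that $W^{\ell+1},\dots,W^L$ and $a$ have operator norm at most $B\sqrt m$, and that these matrices are spiked. Then*

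$$\frac{|\Delta U_i|}m\le\Big(C+\frac{C_B\,n}{\sqrt m}\Big)\sum_{k\ge\ell}\|q_i^k\|_m+\frac{C_B}{m\tau}.$$

*Here $C$ depends only on $(\sigma,L)$, and $C_B$ is a polynomial in $B$ that depends only on $(\sigma,L)$. Without the spiked hypothesis, the bound holds with $C_B$ in place of $C$.*

### 2.3 The Langevin dynamics

Define the unnormalized Gibbs measure and its Dirichlet form by

$$\pi=\pi_\tau:=e^{-U}\gamma,\qquad \mathcal E(u):=\int|\nabla u|^2\,\mathrm d\pi .$$

For a probability measure $\rho=g\pi$, we have $F_\tau(\rho)=\frac\tau m\int g\log g\,\mathrm d\pi\ge0$.

We use the following standard facts (Bakry et al., 2014). The diffusion (3) does not explode and is reversible for $\pi$. It carries a finite measure $g_0\pi$ to $g_t\pi$, where $g_t$ is smooth for $t>0$. Both $\sup g_t$ and $\int g_t\log g_t\,\mathrm d\pi$ are non-increasing, and for bounded $g_0$,

$$\frac{\mathrm d}{\mathrm dt}\int g_t^2\,\mathrm d\pi=-2\tau\mathcal E(g_t),\qquad \frac{\mathrm d}{\mathrm dt}\int g_t\log g_t\,\mathrm d\pi=-4\tau\mathcal E(\sqrt{g_t}).\tag{7}$$

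From now on, $u$ denotes a bounded, non-negative, locally Lipschitz function with $\mathcal E(u)<\infty$, such that $\rho=u^2\pi$ is a probability measure. Let $X$ be a vector field that acts on one block of parameters and is $\mathcal C^1$ in that block, with $X$ and $\operatorname{div}X$ of polynomial growth. Integration by parts gives

$$\big|\mathbf E_\rho[X\cdot(\theta+\nabla U)-\operatorname{div}X]\big|=2\Big|\int u\,X\cdot\nabla u\,\mathrm d\pi\Big|\le2\sqrt{\mathcal E(u)\,\mathbf E_\rho|X|^2}.\tag{8}$$

### 2.4 Gaussian estimates

We use the Gaussian Poincaré inequality $\operatorname{Var}_\gamma\varphi\le\int|\nabla\varphi|^2\mathrm d\gamma$ and the Gaussian log-Sobolev inequality $\operatorname{Ent}_\gamma(\varphi^2)\le2\int|\nabla\varphi|^2\mathrm d\gamma$. We also need two facts about an $A$-Lipschitz function $\varphi$.

- **(G1)** It holds $\log\mathbf E_\gamma e^{\varphi}\le\mathbf E_\gamma\varphi+A^2/2$.
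- **(G2)** The probability measure proportional to $e^{-\varphi}\gamma$ satisfies a Poincaré inequality whose constant depends only on $A$, and not on the dimension. Indeed, it is the image of $\gamma$ under a map whose Lipschitz constant depends only on $A$ (Fathi et al., 2024; Brigati and Pedrotti, 2024).

Since $\mathbf E_\gamma\Lambda\le\sqrt d+2L$, fact (G1) shows that any measure $\rho\le e^{Mm}\gamma$ satisfies

$$\rho\big(\Lambda>\sqrt d+2L+\sqrt{2M}+s\big)\le e^{-ms^2/2},\qquad s\ge0.\tag{9}$$

The following lemma is proved in Appendix A.

**Lemma 2.3.** *For every $M$ there are $B,\kappa>0$ such that, for $m\ge n$,*

$$\gamma\big(\Lambda>B\ \text{ or }\ \lambda_{\min}(K)<\kappa\big)\le e^{-Mm}.$$

## 3 Global convergence at any depth

In this section and the next, $L\ge2$ and Assumptions 1 and 2 are in force. Our main results are the following.

**Theorem 3.1 (Convergence in width-independent time).** *There is a constant $C$, depending only on the model, with the following property. For all $\tau\in(0,1]$ and $M\ge0$, there exist $T$ and $m_0$ such that, if $m\ge m_0$ and $\rho_0\le e^{Mm}\gamma$, then*

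$$\mathbf E\,G(\theta_t)\le F_\tau(\rho_t)\le C\tau\qquad\text{for all }t\ge T.$$

**Theorem 3.2 (Exponential convergence to a global minimizer).** *There are $\tau_*,\kappa_*,C>0$, depending only on the model, with the following property. In the setting of Theorem 3.1, let $\tau\le\tau_*$, and set the temperature to zero at a time $t_0\ge T$. With probability at least $1-2e^{-m}$, $\theta_t$ converges to a point where $G=0$, and*

$$G(\theta_t)\le C\tau\, e^{-\kappa_*(t-t_0)}\qquad\text{for all }t\ge t_0 .$$

Two comments are in order.

- The standard initialization corresponds to $M=0$. One may also start from $\gamma$ conditioned on any event of probability at least $e^{-Mm}$, such as a large risk or a nearly singular kernel.
- If $y\neq0$, the order $\tau$ is optimal for the free energy. Under $\gamma$ and given the hidden weights, $f\sim\mathcal N(0,K/m)$. By (5) and (9), this gives $\gamma(|f|>|y|/2)\le e^{-cm}$ for large $m$. Hence $\pi$ has exponentially small mass, and $\min F_\tau=-\frac\tau m\log\int\mathrm d\pi\ge c\tau$.

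Both theorems follow from a functional inequality. It takes the place of the "entropy sandwich" of the convex theory.

**Proposition 3.3 (No metastable state of large free energy).** *There is $C_*\ge1$, depending only on the model, such that for every $M$ there exist $\eta>0$ and $m_1$ with the following property. If $\tau\in(0,1]$, $m\tau^2\ge m_1$ and $u^2\le e^{Mm}$, then*

$$\mathcal E(u)\le\eta m\quad\Longrightarrow\quad\int u^2\log u^2\,\mathrm d\pi\le C_*m .$$

The hypothesis already bounds the integral by $Mm$. The content of the proposition is that $C_*$ does not depend on $M$.

### 3.1 Proof of the theorems

**Lemma 3.4 (Relaxation).** *For every $M>0$ there exist $S$ and $m_1$ with the following property. Let $\tau\in(0,1]$ and $m\tau^2\ge m_1$. If $g_0\pi$ has mass at most one and $g_0\le e^{Mm}$, then for $t\ge S/\tau$ and every event $E$,*

$$\int g_t^2\,\mathrm d\pi\le e^{C_*m}\qquad\text{and}\qquad\int_Eg_t\,\mathrm d\pi\le\sqrt{e^{C_*m}\pi(E)}.\tag{10}$$

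*Proof.* The function $A(t):=\int g_t^2\,\mathrm d\pi$ is non-increasing, and $A(0)\le e^{Mm}$. Suppose that $A(t)>e^{C_*m}$, and let $u=g_t/\sqrt{A(t)}$. Then $u^2\le e^{2Mm}$. By Jensen's inequality,

$$\int u^2\log\frac1{g_t}\,\mathrm d\pi\le\log\int\frac{u^2}{g_t}\,\mathrm d\pi\le-\log A(t).$$

Hence $\int u^2\log u^2\,\mathrm d\pi\ge\log A(t)>C_*m$. Proposition 3.3, applied at level $2M$, gives $\mathcal E(u)>\eta m$. By (7), $(\log A)'\le-2\tau\eta m$, so we can take $S=M/(2\eta)$. The second inequality in (10) follows by Cauchy–Schwarz. ∎

*Proof of Theorem 3.1.* By (9), choose $B$ such that $\rho_0(\Lambda>B)\le e^{-m}$. Write $\rho_0=g_0\pi+\tilde g_0\pi$, where the two parts are the restrictions to $\{\Lambda\le B\}$ and to its complement, and let them evolve separately.

By (5), $g_0\le e^{(M+C_B/\tau)m}$. Lemma 3.4 therefore provides $T$ and $m_0$ such that (10) holds for $t\ge T$. Jensen's inequality then gives $\int g_t\log g_t\,\mathrm d\pi\le C_*m+1$. For the other part,

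$$\int\tilde g_t\log\tilde g_t\,\mathrm d\pi\le\int\tilde g_0\log\tilde g_0\,\mathrm d\pi\le\int_{\Lambda>B}(Mm+U)\,\mathrm d\rho_0,$$

which tends to $0$ as $m\to\infty$ by (5) and (9). Since $(s+s')\log(s+s')\le s\log(2s)+s'\log(2s')$, we obtain $F_\tau(\rho_t)\le(C_*+1)\tau$ for $m$ large. ∎

*Proof of Theorem 3.2.* Let $B_*$ and $\kappa_*$ be given by Lemma 2.3 at level $C_*+3$. They depend only on the model. The event

$$E=\{\Lambda>B_*\}\cup\{\lambda_{\min}(K)<\kappa_*\}\cup\{G>(C_*+3)\tau\}$$

satisfies $\pi(E)\le2e^{-(C_*+3)m}$. By (10), it has mass at most $e^{-m}$ under $g_{t_0}\pi$, so $\rho_{t_0}(E)\le2e^{-m}$.

Outside $E$ we use the classical local argument (see e.g. Oymak and Soltanolkotabi, 2019). The map $K$ is $C/\sqrt m$-Lipschitz on $\{\Lambda\le B_*+1\}$. So there is $\epsilon\in(0,1]$, depending only on the model, such that $K\succeq\frac{\kappa_*}2I$ on the ball of radius $\epsilon\sqrt m$ around $\theta_{t_0}$. On this ball,

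$$m|\nabla G|^2\ge m|\nabla_aG|^2=r^\top Kr\ge\kappa_*G .$$

As long as the flow $\dot\theta=-m\nabla G$ stays in the ball, we thus have

$$\frac{\mathrm d}{\mathrm dt}G\le-\kappa_*G,\qquad|\dot\theta|\le-2\sqrt{m/\kappa_*}\,\frac{\mathrm d}{\mathrm dt}\sqrt G .$$

Choose $\tau_*\le1$ with $4(C_*+3)\tau_*<\kappa_*\epsilon^2$. The trajectory then has length less than $\epsilon\sqrt m$. It never leaves the ball, and it converges. ∎

The rest of this section proves Proposition 3.3, in three stages. The noise keeps most of each weight matrix Gaussian, so a large residual sends a large backward signal to the bottom of the network. A large signal there makes the first-layer neurons unstable, which forces $|r|=O(\tau)$. Finally, the Euler identity turns the bound on the signals into a bound on the weights.

### 3.2 The backward signal does not vanish

Let $\mathcal R$ be the set of parameters such that $\|a\|_m\ge\frac12$ and, for all $\ell<L$ and $i\le n$,

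$$\|W^{\ell+1}\Pi_\ell^\perp\|_{\rm op}\le3\sqrt m,\qquad\|q_i^\ell\|_m\ge\tfrac12\|p_i^{\ell+1}\|_m .$$

On $\mathcal R$, the matrices $W^2,\dots,W^L$ are spiked. Since $\|p_i^\ell\|_m\ge(\inf\sigma')\|q_i^\ell\|_m$, there is $C_1=C_1(\sigma,L)\ge1$ such that

$$\|q_i^k\|_m+\frac{|r_i|}\tau\le C_1\|p_i^\ell\|_m\qquad\text{on }\mathcal R,\ \text{ for }1\le\ell\le k\le L.\tag{11}$$

**Lemma 3.5.** *There is $C=C(L)$ such that, if $m\ge Cn$, every $\rho=u^2\pi$ satisfies*

$$\rho(\mathcal R^c)\le C\,\frac{1+\mathcal E(u)}m.$$

*Proof.* Fix $\ell<L$. Freeze all the blocks other than $W^{\ell+1}$; this determines $\Pi_\ell$. Freeze $W^{\ell+1}\Pi_\ell$ as well. The remaining variable $Y=W^{\ell+1}\Pi_\ell^\perp$ ranges over a linear space, and neither $U$ nor $p_i^{\ell+1}$ depends on it. Its conditional law under $\pi$ is therefore standard Gaussian.

Under this law, $\|Y\|_{\rm op}>3\sqrt m$ with probability at most $e^{-m/2}$. Moreover,

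$$\Pi_\ell^\perp q_i^\ell=m^{-1/2}Y^\top p_i^{\ell+1}\sim\mathcal N\big(0,\|p_i^{\ell+1}\|_m^2\,\Pi_\ell^\perp\big),$$

and $\Pi_\ell^\perp$ has rank at least $m-n$. By the lower tail of the $\chi^2$ law, the set $E$ where one of the conditions of index $\ell$ fails has Gaussian measure at most $e^{-cm}$, with $c$ universal. The entropy inequality and the log-Sobolev inequality in $Y$ give

$$cm\int_Eu^2\,\mathrm d\gamma\le\operatorname{Ent}_\gamma(u^2)+\log\Big(\int e^{cm\mathbf 1_E}\mathrm d\gamma\Big)\int u^2\,\mathrm d\gamma\le2\int|\nabla_Yu|^2\,\mathrm d\gamma+\log2\int u^2\,\mathrm d\gamma .$$

Integrating over the frozen variables, we get $cm\,\rho(E)\le2\mathcal E(u)+\log2$. The condition on $a$ is treated in the same way, with $Y=\Pi_L^\perp a$. ∎

### 3.3 A large backward signal is unstable

It is convenient to argue along sequences. We call a sequence of triples $(m,\tau,u)$ *quasi-stationary* if

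$$\tau\le1,\qquad m\tau^2\to\infty,\qquad\mathcal E(u)=o(m).$$

We call it *confined* if, in addition, $u$ vanishes outside

$$\Omega_B:=\{\Lambda\le B,\ |r|\le B\tau\}$$

for some fixed $B\ge3$. An event holds *w.h.p.* if its probability under $\rho=u^2\pi$ tends to one. By Lemma 3.5, $\mathcal R$ holds w.h.p. along any quasi-stationary sequence. Define

$$P:=\Big(\sum_i\|p_i^2\|_m^2\Big)^{1/2},\qquad Q:=\max_{i\le n,\ 2\le\ell\le L}\|q_i^\ell\|_m .$$

Here $p_i^2$ is the signal at layer $2$. By (11), $Q\le C_1P$ and $|r|\le C_1\tau P$ on $\mathcal R$.

**Lemma 3.6.** *There is $P_*$, depending only on the model and not on $B$, such that $P\le P_*$ w.h.p. along every confined sequence.*

*Proof.* Let $R_0=\sqrt2B$ and fix $R\ge\max(R_0,R_1)$. We will send $R$ to infinity at the very end.

**Step 1: removing one neuron.** Fix $j\le m$ and write $\theta=(\theta',w,v)$, where $w\in\mathbb R^d$ is the $j$-th row of $W^1$ and $v\in\mathbb R^m$ is the $j$-th column of $W^2$. When $v=0$, the quantities attached to the layers $\ell\ge2$ depend only on $\theta'$. We mark them with a circle. Thus

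$$h_i^2=h_i^{2,\circ}+\zeta_i(w)\frac v{\sqrt m}.$$

Put

$$\Psi(w,v):=U-U^\circ,\qquad b(w):=\nabla_v\Psi(w,0)=\frac1{\sqrt m}\sum_i\zeta_i(w)\,p_i^{2,\circ}.$$

Call $\theta'$ *admissible* if $|r^\circ|\le2B\tau$, $|a|\le B\sqrt m$, and $W^3,\dots,W^L$ are spiked with operator norms at most $B\sqrt m$.

Let $\bar\Psi(w,v):=\Psi(w,\bar v)$, where $\bar v$ is the projection of $v$ onto the ball of radius $B\sqrt m$. Write $\mathbf E_v$ for the expectation over $v\sim\gamma$. Lemma A.1 proves the following estimates, for $m\tau^2$ large and uniformly over admissible $\theta'$ and $|w|\le R$:

- **(a)** $P^\circ+Q^\circ\le C_B$, and $\bar\Psi(w,\cdot)$ is $C_B|\zeta(w)|$-Lipschitz;
- **(b)** $\mathbf E_v\big[|P-P^\circ|^2+|Q-Q^\circ|^2+|\nabla_v\bar\Psi-b(w)|^2\big]=o(1)$;
- **(c)** $|\mathbf E_v\bar\Psi|\le CQ^\circ|\zeta(w)|^2+o(1)$.

Here $C_B$ does not depend on $R$, and $C$ depends on neither $B$ nor $R$.

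**Step 2: the effective potential of the neuron.** Let $\Phi(w):=\log\mathbf E_ve^{-\bar\Psi(w,v)}$. By (a), (c), Jensen's inequality and (G1),

$$|\Phi(w)|\le C_B(1+|w|^2).\tag{12}$$

We also need a sharper lower bound. The function $D:=\bar\Psi-\mathbf E_v\bar\Psi-b\cdot v$ is centered. By (b) and the Gaussian Poincaré inequality, it tends to zero in $L^2(\gamma)$. Moreover,

$$e^{\Phi}=e^{|b|^2/2-\mathbf E_v\bar\Psi}\ \mathbf E_{v\sim\mathcal N(-b,I)}\,e^{-D}.$$

The density of $\mathcal N(-b,I)$ has norm $e^{|b|^2/2}\le C_{B,R}$ in $L^2(\gamma)$. Jensen's inequality, Cauchy–Schwarz and (c) thus yield

$$\Phi(w)\ge\tfrac12|b(w)|^2-CQ^\circ|\zeta(w)|^2-o(1).\tag{13}$$

The first term is what the neuron gains by aligning its outgoing weights against the backward signal, and it is quadratic in that signal. The second term is the cost of the noise that the neuron sends upwards, and it is only linear.

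**Step 3: a Poincaré inequality for the neuron.** Fix an admissible $\theta'$. Define the probability measures

$$\nu_w(\mathrm dv):=e^{-\bar\Psi(w,v)-\Phi(w)}\gamma(\mathrm dv),\qquad\omega(\mathrm dw)\propto\mathbf 1_{|w|\le R}\,e^{\Phi(w)}\gamma(\mathrm dw),\qquad\hat\pi:=\omega(\mathrm dw)\,\nu_w(\mathrm dv).$$

By (a) and (G2), $\nu_w$ has Poincaré constant at most $C_{B,R}$. By (a) and (G1), the density $\mathrm d\nu_w/\mathrm d\gamma$ and its inverse have norm at most $C_{B,R}$ in $L^2(\gamma)$.

Consider the Gaussian average $\bar u(w):=\mathbf E_vu(\theta',w,v)$. By Cauchy–Schwarz,

$$\Big(\bar u(w)-\int u\,\mathrm d\nu_w\Big)^2\le C_{B,R}\operatorname{Var}_{\nu_w}u,\qquad|\nabla\bar u(w)|^2\le C_{B,R}\int|\nabla_wu|^2\,\mathrm d\nu_w .$$

The first bound implies $\int(u-\bar u)^2\,\mathrm d\nu_w\le C_{B,R}\int|\nabla_vu|^2\,\mathrm d\nu_w$. By (12), the density of $\omega$ on the ball is bounded above and below, so $\operatorname{Var}_\omega\bar u\le C_{B,R}\int|\nabla\bar u|^2\,\mathrm d\omega$. Together these estimates give

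$$\operatorname{Var}_{\hat\pi}u\le C_{B,R}\int|\nabla_{w,v}u|^2\,\mathrm d\hat\pi .$$

Since $u^2\le2(\int u\,\mathrm d\hat\pi)^2+2(u-\int u\,\mathrm d\hat\pi)^2$, every set $E$ satisfies

$$\int_Eu^2\,\mathrm d\hat\pi\le2\hat\pi(E)\int u^2\,\mathrm d\hat\pi+C_{B,R}\int|\nabla_{w,v}u|^2\,\mathrm d\hat\pi .\tag{14}$$

The function $u$ vanishes for $|v|>B\sqrt m$, and $\bar\Psi=\Psi$ elsewhere. In the three integrals of (14), $\hat\pi$ is therefore proportional to the conditional law of $\pi$ given $\theta'$, restricted to $|w|\le R$.

**Step 4: conclusion.** Let $P_*\ge3$ be a constant to be chosen, and set

$$E_j:=\Omega_B\cap\mathcal R\cap\{P>P_*\}\cap\{|w|\le R_0\}.$$

On $E_j$ we have $|r-r^\circ|\le C_B/\sqrt m=o(\tau)$, so $\theta'$ is admissible. We bound the $\hat\pi$-measure of the section of $E_j$ at an admissible $\theta'$. There are two cases.

*First case: $P^\circ\ge P_*-1$ and $Q^\circ\le2C_1P^\circ$.* We have $|b(w)|^2=\zeta^\top\Gamma\zeta$, where $\Gamma$ is a Gram matrix of trace $(P^\circ)^2$. By (13) and Lemma 2.1, the average of $\Phi(w)-|w|^2/2$ over the ball of radius $R$ is at least

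$$R^2\big(c(P^\circ)^2-CP^\circ-\tfrac12\big)-o(1).$$

We choose $P_*$, depending only on the model, such that the bracket is at least $2$ whenever $P^\circ\ge P_*-1$. By Jensen's inequality, $\int_{|w|\le R}e^\Phi\,\mathrm d\gamma\ge ce^{R^2}$. With (12), this gives $\omega(|w|\le R_0)\le C_Be^{-R^2}$.

*Second case: one of these two inequalities fails.* On $E_j$ we have $P>P_*$ and $Q\le C_1P$. If $|P-P^\circ|+|Q-Q^\circ|\le1$ held at some point of the section, we would be in the first case. By (b), the section thus has Gaussian measure $o(1)$ in $v$, uniformly in $w$. By the $L^2$ bound on $\mathrm d\nu_w/\mathrm d\gamma$, its $\hat\pi$-measure is $o(1)$.

We insert these bounds in (14) and integrate over $\theta'$:

$$\rho(E_j)\le C_Be^{-R^2}+o(1)+C_{B,R}\int|\nabla_{w,v}u|^2\,\mathrm d\pi .$$

Different neurons have disjoint blocks $(w,v)$, so the last integrals sum to at most $\mathcal E(u)$. On $\Omega_B$, at least half of the rows of $W^1$ have norm at most $R_0$. Averaging over $j$, we get

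$$\tfrac12\,\rho\big(\mathcal R\cap\{P>P_*\}\big)\le C_Be^{-R^2}+o(1)+C_{B,R}\frac{\mathcal E(u)}m .$$

We conclude by taking the limit along the sequence, and then $R\to\infty$. ∎

### 3.4 The weights are bounded

We will *localize* sequences as follows. Let $\chi$ take values in $[0,1]$, with Lipschitz constant $o(\sqrt m)$ and $\liminf\int\chi^2\,\mathrm d\rho>0$. If $u$ is quasi-stationary, then so is $\chi u/\|\chi u\|_{L^2(\pi)}$, because $\mathcal E(\chi u)\le2\mathcal E(u)+2\operatorname{Lip}(\chi)^2$.

**Lemma 3.7.** *There is $C$, depending only on the model and not on $B$, such that $|r|\le C\tau$ and $\Lambda\le C$ w.h.p. along every confined sequence.*

*Proof.* By Lemmas 3.5 and 3.6, w.h.p. $P+Q+|r|/\tau\le C$, and hence also $|f|\le C$. By (6), w.h.p.

$$|\langle p_i^\ell,h_i^\ell\rangle_m|\le C\quad(\ell\ge2),\qquad|\langle p_i^1,h_i^1\rangle_m|\le C\big(1+\|W^2\|_{\rm op}/\sqrt m\big).\tag{15}$$

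All these quantities are at most $C_B$ on $\Omega_B$, so exceptional events contribute $o(1)$ to their expectations.

Apply (8) to the vector fields $X=a$, $X=W^\ell\Pi_{\ell-1}$ for $2\le\ell\le L$, and $X=W^1$, each acting on its own block. Their divergences are $m$, at most $mn$, and $md$. All of them satisfy $|X|^2\le nB^2m$ on $\Omega_B$. Dividing by $m$, we find

$$\begin{aligned}
\mathbf E_\rho\|a\|_m^2&=1-\mathbf E_\rho[r\cdot f/\tau]+o(1),\\
\mathbf E_\rho|W^\ell\Pi_{\ell-1}|^2/m&\le n-\textstyle\sum_i\mathbf E_\rho\langle p_i^\ell,h_i^\ell\rangle_m+o(1),\\
\mathbf E_\rho|W^1|^2/m&=d-\textstyle\sum_i\mathbf E_\rho\langle p_i^1,h_i^1\rangle_m+o(1).
\end{aligned}$$

The first two right-hand sides are at most $C+o(1)$. On $\mathcal R$ we have $\|W^\ell\|_{\rm op}\le3\sqrt m+|W^\ell\Pi_{\ell-1}|$, so by (15) the same is true of the third. Hence there is $C_2$, depending only on the model, such that

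$$\limsup\mathbf E_\rho\Lambda^2\le C_2^2$$

along every confined sequence.

Suppose now that $\rho(\Lambda>C_2+2)$ stays away from zero along a subsequence. Localizing with $\chi=\min(1,(\Lambda-C_2-1)_+)$ produces a confined sequence on which $\Lambda\ge C_2+1$. This contradicts the last display. ∎

### 3.5 Proof of Proposition 3.3

Fix $M$ and take a quasi-stationary sequence with $u^2\le e^{Mm}$. We will show that

$$\limsup\frac1m\int u^2\log u^2\,\mathrm d\pi\le C,$$

with $C$ independent of $M$. The proposition then follows with $C_*=C+1$, because its failure for some $M$ would produce a sequence that violates this bound.

**Step 1: confinement.** We have $\rho\le e^{Mm}\gamma$. By (9), each moment of $\Lambda$ is bounded along the sequence. By Lemma 2.3, there are $B$ and $\kappa$, depending on $M$, such that $\mathcal G:=\{\Lambda\le B,\ K\succeq\kappa I\}$ satisfies $\rho(\mathcal G^c)\le e^{-m}$.

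Let $Z$ be the matrix with columns $z_i^L$, so that $\nabla_aU=Zr/\tau$. Apply (8) to $X=\Pi_La+Zr/\tau$, acting on the block $a$. Here $X\cdot(a+\nabla_aU)=|X|^2$ and $\operatorname{div}X\le n+\operatorname{tr}K/\tau$. Therefore

$$\mathbf E_\rho|X|^2\le2\,\mathbf E_\rho[n+\operatorname{tr}K/\tau]+4\mathcal E(u)=o(m).$$

Since $\|Zr\|_m^2=r^\top Kr$, we obtain

$$\frac{|r|}\tau\le\frac{B+\|X\|_m}{\sqrt\kappa}\quad\text{on }\mathcal G,\qquad\text{with }\ \mathbf E_\rho\|X\|_m^2\to0.\tag{16}$$

In particular, there is $B'\ge3$, depending on $M$, such that $\theta\in\Omega_{B'-1}$ w.h.p. Localize with $\chi=\varphi(\Lambda)\,\varphi(|r|/\tau)$, where $\varphi(s)=\min(1,(B'-s)_+)$. The Lipschitz constant of $\chi$ is at most $C_{B'}/(\tau\sqrt m)=o(1)$.

The localized sequence is confined, and its distance to $\rho$ in total variation tends to zero. By Lemma 3.7, $|r|\le C\tau$ and $\Lambda\le C$ w.h.p. under $\rho$, with $C$ independent of $M$.

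**Step 2: entropy.** Let $V:=(|\nabla U|^2+U)/m$. By Step 1 and (5), $V\le C$ w.h.p. Exceptional events do not affect the expectation of $V$, for two reasons:

- On $\mathcal G$, (5) and (16) give $V\le C_M(1+\|X\|_m^2)$.
- On $\mathcal G^c$, $V$ is at most $\tau^{-2}=o(m)$ times a polynomial in $\Lambda$, and $\rho(\mathcal G^c)\le e^{-m}$.

Hence $\limsup\mathbf E_\rho V\le C$. The Gaussian log-Sobolev inequality, applied to $ue^{-U/2}$, gives $H(\rho|\gamma)\le4\mathcal E(u)+\mathbf E_\rho|\nabla U|^2$. Finally,

$$\frac1m\int u^2\log u^2\,\mathrm d\pi=\frac{H(\rho|\gamma)+\mathbf E_\rho U}m\le\frac{4\mathcal E(u)}m+\mathbf E_\rho V\le C+o(1).\qquad∎$$

## 4 Convergence under fast annealing

The time $T$ in Theorem 3.1 comes from Lemma 3.4 at a level of order $1/\tau$, and it may grow very fast as $\tau\to0$. Annealing avoids this, because it keeps the level bounded.

Given $\alpha>0$ and an integer $\bar k$, let $t_k:=\alpha(2^k-1)$. We run (3) from $\theta_0\sim\gamma$ with the temperature

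$$\tau_t=2^{-k}\ \text{ for }t\in[t_k,t_{k+1}),\ 0\le k\le\bar k,\qquad\tau_t=0\ \text{ for }t\ge t_{\bar k+1}.$$

Until the switch-off, $\tau_t$ lies between $\alpha/(\alpha+t)$ and $2\alpha/(\alpha+t)$.

**Theorem 4.1 (Annealing at rate $1/t$).** *There are $\alpha_*$, $m_1$ and $C$, depending only on the model, such that the following holds for $\alpha\ge\alpha_*$ and $m\ge4^{\bar k}m_1$. For each $t<t_{\bar k+1}$, with probability at least $1-(2\bar k+2)e^{-m}$,*

$$G(\theta_t)\le\frac{C\alpha}{\alpha+t}.$$

*Suppose moreover that $2^{-\bar k}\le\tau_*$. Then, with the same probability, $\theta_t$ converges to a zero of $G$, and*

$$G(\theta_t)\le C\,2^{-\bar k}e^{-\kappa_*(t-t_{\bar k+1})}\qquad\text{for all }t\ge t_{\bar k+1}.$$

For general convex functionals, logarithmic cooling cannot be avoided, as noted by Chizat (2022). The faster rate is possible here because the network can interpolate the data at a bounded entropy cost per neuron. The experiments in that paper, on a different objective, also use a $1/t$ schedule followed by a switch-off.

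*Proof.* By (5) and (9), there is $G_0$ such that $\gamma(G>G_0)\le e^{-m}$. Set $M=\max(G_0,2C_*+3)$, and let $\alpha_*=S$ and $m_1$ be given by Lemma 3.4.

We claim that, for $k\le\bar k$, the law of $\theta_{t_k}$ dominates a measure $g\,\pi_{2^{-k}}$ with $g\le e^{Mm}$ and with mass at least $1-(2k+1)e^{-m}$. For $k=0$, we take the restriction of $\gamma$ to $\{G\le G_0\}$.

Assume the claim for $k$, and let $\tau=2^{-k}$. Stage $k$ lasts $\alpha/\tau\ge S/\tau$, so at its end the transported density $g$ satisfies (10). Each of the sets

$$\{g>e^{(C_*+1)m}\}\qquad\text{and}\qquad\{U>(C_*+2)m\}$$

then has mass at most $e^{-m}$ under $g\pi_\tau$, and we discard both. Since $\pi_{\tau/2}=e^{-U}\pi_\tau$, what remains has density $ge^U\le e^{(2C_*+3)m}$ with respect to $\pi_{\tau/2}$. This proves the claim for $k+1$.

During stage $k$ the density stays below $e^{Mm}$, so the set $\{G>(M+1)\tau\}$ has mass at most $e^{-m}$. This gives the first statement. For the second, (10) holds at time $t_{\bar k+1}$, and we conclude as in the proof of Theorem 3.2. ∎

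## 5 Application: polynomial bounds for linearly independent inputs

When the inputs are linearly independent, the first layer receives the backward signal without cancellation between data points. Lemmas 2.3 and 3.6 are then unnecessary, and all the bounds become polynomial.

**Theorem 5.1.** *Let $\sigma$ satisfy Assumption 1. Suppose that $|x_i|\le1$ and $(x_i\cdot x_{i'})_{i,i'}\succeq\lambda I_n$ with $\lambda>0$. Let $\tau\in(0,1]$, $\theta_0\sim\gamma$, and $N:=n+|y|+1/\lambda+1/\tau$. There are $C$ and $k$, depending only on $(\sigma,L)$, such that the following holds for $m,T\ge N^k$. There is an event $\mathcal A$, determined by $\theta_0$ and of probability at least $1-e^{-m}$, such that*

$$\frac1T\int_0^T\mathbf E[G(\theta_t)\,|\,\mathcal A]\,\mathrm dt\le C\,\frac{n+|y|^2}{\lambda^2}\,\tau^2 .$$

The dimension $d$ does not appear. The theorem therefore applies to arbitrary distinct inputs after any fixed, normalized feature map with a positive definite Gram matrix, such as a frozen random first layer.

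*Proof.* In this proof $C$ depends only on $(\sigma,L)$, and $\mathrm{poly}$ stands for a power of $N$ whose exponent depends only on $(\sigma,L)$. The part of $W^1$ orthogonal to the span of the inputs evolves independently and does not affect $G$. We may thus assume that $d=n$.

Let $\mathcal A=\{\Lambda(\theta_0)\le\sqrt n+2L+\sqrt2\}$, and let $g_t\pi$ be the law of $\theta_t$ given $\mathcal A$. By (5), $g_t\le e^{m\,\mathrm{poly}}$. By (9), each fixed moment of $\Lambda$ is then at most $\mathrm{poly}$, uniformly in $t$. Put $\epsilon_t:=(1+\mathcal E(\sqrt{g_t}))/m$. By (7),

$$\frac1T\int_0^T\epsilon_t\,\mathrm dt\le\frac1m+\frac{\mathrm{poly}}T .\tag{17}$$

Fix $t>0$, and let $P_1:=(\sum_i\|p_i^1\|_m^2)^{1/2}$. Apply (8) to $X=\nabla_{W^1}U=\sum_ip_i^1x_i^\top$. Since $|X|^2\ge\lambda mP_1^2$, we get

$$\lambda\,\mathbf EP_1^2\le2\,\mathbf E\sum_i\Big(\frac{|x_i|^2}m\Delta_{h_i^1}U_i-\langle p_i^1,h_i^1\rangle_m\Big)+4\epsilon_t .$$

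On $\mathcal R$, we bound the Laplacians by Lemma 2.2, and the inner products by (6) together with $r\cdot f\ge-|r||y|$. By (11), the sum is then at most $C(\sqrt n+|y|)P_1$, plus a term of expectation at most $\mathrm{poly}/\sqrt m$. By Lemma 3.5 and Cauchy–Schwarz, the complement of $\mathcal R$ contributes at most $\mathrm{poly}\cdot\sqrt{\epsilon_t}$. Solving for $\mathbf EP_1^2$ gives

$$\mathbf EP_1^2\le C\,\frac{n+|y|^2}{\lambda^2}+\mathrm{poly}\cdot(\epsilon_t+\sqrt{\epsilon_t}).$$

By (11) again, $\mathbf EG\le C\tau^2\,\mathbf EP_1^2+\mathrm{poly}\cdot\sqrt{\epsilon_t}$. We average over $t$, using (17) and Jensen's inequality. For $k$ large enough, the error terms are at most $\tau^2$. ∎

**Limitations.** Our results leave several things unproved.

- They concern the training risk on a finite sample, in continuous time. They say nothing about generalization or step sizes.
- They reach the minimum of $F_\tau$ only up to a constant factor. Unlike the two-layer theory, they do not show that $\rho_t$ approaches its minimizer in a time independent of the width.
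- In Sections 3 and 4 the dependence of the constants on the model is not tracked, and it should be expected to be very large.
- The condition $\inf\sigma'>0$ is essential to (11). Activations such as ReLU, GELU or tanh are not covered, since a layer may then block the backward signal of a data point.

## 6 Conclusion

For deep networks with smooth leaky activations in the mean-field scaling, a period of noise and weight decay whose length does not depend on the width is enough to make gradient flow converge to a global minimizer. Convexity in the law of the neurons, on which the two-layer theory rests, is therefore not needed for global convergence. Two effects of the noise replace it: it preserves the Gaussian bulk of each weight matrix, and it lets individual neurons cross barriers of bounded height.

Two questions seem natural. The first is whether saturating activations create true metastable states at arbitrarily low temperature. The second is whether Proposition 3.3 has a version that is uniform in the sample size, which would give guarantees for the population risk.

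## Appendix A. Additional proofs

*Proof of Lemma 2.2.* We drop the index $i$, and write $h=h^\ell$; subscripts $j$ now denote coordinates. The Jacobians $J_k$ of the maps $h\mapsto h^k$ satisfy

$$J_\ell=I,\qquad J_{k+1}=m^{-1/2}W^{k+1}\operatorname{diag}(\sigma'(h^k))J_k.$$

Hence $\|J_k\|_{\rm op}\le C_B$ and $|\nabla f|^2\le C_B/m$. If $\varphi$ is a linear function of one of the layers, the chain rule gives

$$\Delta\varphi=\sum_{k\ge\ell}\sum_{j\le m}\frac{\partial\varphi}{\partial z_j^k}\,\sigma''(h_j^k)\,|\nabla h_j^k|^2 .\tag{18}$$

Here $\partial\varphi/\partial z^k$ is the gradient of $\varphi$ seen as a function of $z^k$, and it is zero if $z^k$ is computed after $\varphi$. Taking $\varphi=f$, we get

$$\Delta U_i=\frac m\tau|\nabla f|^2+\sum_{k,j}q_j^k\,\sigma''(h_j^k)\,|\nabla h_j^k|^2 .$$

The first term is at most $C_B/\tau$.

If the matrices are spiked, expanding the product gives $J_k=J_k'+J_k''$. The matrix $J_k'$ contains only the factors of norm at most $3\sqrt m$, so $\|J_k'\|_{\rm op}\le C$. The matrix $J_k''$ has rank at most $nL$ and operator norm at most $C_B$, so $|J_k''|^2\le C_Bn$. Since $\nabla h_j^k$ is the $j$-th row of $J_k$,

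$$\sum_j|q_j^k|\,|\nabla h_j^k|^2\le C\sum_j|q_j^k|+C_Bn\max_j|q_j^k|\le\big(Cm+C_Bn\sqrt m\big)\|q^k\|_m .$$

Without the spiked hypothesis, we use $|\nabla h_j^k|\le C_B$ instead. ∎

*Proof of Lemma 2.3.* The bound on $\Lambda$ is (9). For the kernel, we start with a general observation. Let $Y_1,\dots,Y_m$ be independent vectors in $\mathbb R^n$ such that

$$\sup_{|e|=1}\mathbf P(|e\cdot Y_j|\le s)\le\delta(s),\qquad\text{where }\delta(s)\to0\text{ as }s\to0 .\tag{19}$$

Form $k=\lfloor m/n\rfloor\ge m/(2n)$ disjoint groups of $n$ vectors. Call a group bad if its least singular value is below $s/\sqrt n$. In a bad group, one vector is within distance $s$ of the span of the others. A given group is therefore bad with probability at most $n\delta(s)$.

At least half of the groups are bad with probability at most $(4n\delta(s))^{k/2}$. For any prescribed $M'$, this is below $e^{-M'm}$ if $s$ is small enough. Outside that event,

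$$\frac1m\sum_jY_jY_j^\top\succeq\frac{s^2}{4n^2}I .$$

For the first layer, $Y_j=\zeta(w_j)$ with $w_j\sim\gamma$. By Lemma 2.1, for each unit vector $e$, the function $e\cdot\zeta$ is analytic and not identically zero, so $\mathbf P(e\cdot\zeta=0)=0$. Compactness of the sphere and Fatou's lemma give (19).

Now condition on the first $\ell$ layers, and suppose that $K^\ell\succeq\kappa_\ell I$. The vectors of the next layer are $Y_j=\sigma(\xi_j)$, with $\xi_j$ independent and of law $\mathcal N(0,K^\ell)$. Given a unit vector $e$, choose $i$ with $|e_i|\ge n^{-1/2}$. Conditionally on the other coordinates, the $i$-th coordinate of $\xi_j$ is Gaussian with variance at least $\kappa_\ell$. Since $\inf\sigma'>0$, (19) holds with $\delta(s)=Cs/\sqrt{\kappa_\ell}$. Induction on $\ell$ and a union bound complete the proof. ∎

**Lemma A.1 (Inserting a neuron).** *The estimates (a), (b) and (c) in the proof of Lemma 3.6 hold.*

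*Proof.* Fix an admissible $\theta'$ and a data point $i$, and drop the index $i$. The quantities attached to the layers $\ell\ge2$ are functions of the second-layer preactivation $h$. We evaluate them at $h=h^\circ+sv/\sqrt m$. All the estimates below are uniform in $|s|\le\sup_{|w|\le R}|\zeta(w)|$.

*Proof of (a).* We have $|\nabla_hf|\le C_B/\sqrt m$ everywhere, and $m\tau^2\to\infty$. Hence, for all $v$,

$$\frac{|r-r^\circ|}\tau\le o(1)\,\|v\|_m,\qquad\|q^\ell\|_m+\|p^\ell\|_m\le C_B\frac{|r|}\tau\le C_B\big(1+o(1)\|v\|_m\big).\tag{20}$$

Since $\nabla_v\Psi=m^{-1/2}\sum_i\zeta_i(w)p_i^2$, we get $|\nabla_v\Psi|\le C_B|\zeta(w)|$ on the ball $|v|\le B\sqrt m$. This proves (a).

The complement of this ball has Gaussian measure at most $e^{-2m}$, because $B\ge3$. With (20), it follows that

$$\mathbf E_v|\Psi-\bar\Psi|+\mathbf E_v|\nabla_v\Psi-\nabla_v\bar\Psi|^2=o(1).$$

It is thus enough to prove (b) and (c) with $\Psi$ in place of $\bar\Psi$.

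*Proof of (b).* We first show that the perturbation is spread over all the neurons of each layer. Let $\varphi=h_j^\ell$ be a single coordinate. The gradients $\nabla\varphi$ and $\partial\varphi/\partial z^k$ have Euclidean norm at most $C_B$. By (18) and Cauchy–Schwarz, $|\Delta\varphi|\le C_B\sqrt m$. The heat equation gives

$$\mathbf E_v\,\varphi\Big(h^\circ+\frac{sv}{\sqrt m}\Big)-\varphi(h^\circ)=\frac{s^2}{2m}\int_0^1\mathbf E_v\,\Delta\varphi\Big(h^\circ+\frac{\sqrt t\,sv}{\sqrt m}\Big)\mathrm dt .\tag{21}$$

So the mean of $\varphi$ moves by at most $C_{B,R}/\sqrt m$. By the Gaussian Poincaré inequality, its variance is at most $C_{B,R}/m$. Therefore

$$\max_j\ \mathbf E_v\big(h_j^\ell-h_j^{\ell,\circ}\big)^2\le\frac{C_{B,R}}m .$$

Now write

$$p^\ell-p^{\ell,\circ}=\sigma'(h^\ell)\odot(q^\ell-q^{\ell,\circ})+\big(\sigma'(h^\ell)-\sigma'(h^{\ell,\circ})\big)\odot q^{\ell,\circ}.$$

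The vector $q^{\ell,\circ}$ does not depend on $v$, and $\sigma''$ is bounded. The last term thus satisfies $\mathbf E_v\|\cdot\|_m^2\le C_{B,R}/m$. Moreover, by (4) and (20),

$$\|q^L-q^{L,\circ}\|_m\le o(1)\|v\|_m,\qquad\|q^{\ell}-q^{\ell,\circ}\|_m\le B\,\|p^{\ell+1}-p^{\ell+1,\circ}\|_m\quad(2\le\ell<L).$$

Downward induction on $\ell$ gives

$$\mathbf E_v\|q^\ell-q^{\ell,\circ}\|_m^2+\mathbf E_v\|p^\ell-p^{\ell,\circ}\|_m^2=o(1)\qquad(2\le\ell\le L).\tag{22}$$

Taking $s=\zeta_i(w)$ for each data point $i$, we obtain (b).

*Proof of (c).* By Lemma 2.2 and (22),

$$\frac1m\,\mathbf E_v\Big|\Delta U_i\Big(h^\circ+\frac{sv}{\sqrt m}\Big)\Big|\le CQ^\circ+o(1),$$

where $C$ depends only on $(\sigma,L)$. We apply (21) with $\varphi=U_i$ and $s=\zeta_i(w)$, and sum over $i$. ∎
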